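\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\rk}{\on{rk}}
\newcommand{\DM}{\on{DM}}
\newcommand{\Chow}{\on{Chow}}
\newcommand{\eps}{\varepsilon}

\title{On the standard conjecture of Lefschetz type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\ssec{Background}
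Let $X$ be a smooth projective variety of dimension $r$, and $\eta$ the
class of a hyperplane section. Grothendieck's standard conjecture of
Lefschetz type \cite{G2} predicts that the inverses of the isomorphisms
$$\eta^{r-i}:H^i(X)\to H^{2r-i}(X)$$
are induced by algebraic cycles on $X\times X$. In characteristic zero
it implies the other standard conjectures, and in particular that
homological and numerical equivalence coincide \cite{Kl}. One of its
weakest consequences is the \emph{sign conjecture}, according to which
the projector onto the even part of the cohomology is algebraic.

Two further conjectures on cycles make no reference to the Lefschetz
operator. The first is Grothendieck's \emph{variational conjecture}
\cite{G1}: in a smooth projective family, a monodromy invariant class
which is algebraic on one fiber is algebraic on all of them.
Y.~Andr\'e \cite{A1} deduced it from the Lefschetz conjecture in
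characteristic zero. The second is the conjecture of S.~Kimura
\cite{Ki} and P.~O'Sullivan that \emph{Chow motives are
finite-dimensional}. It implies the sign conjecture.

The problem considered here is whether these conjectures imply the
Lefschetz conjecture. The latter is known to follow from V.~Voevodsky's
nilpotence conjecture \cite{Vo}, which also implies
finite-dimensionality (see \cite{A2}). In characteristic zero
A.~Beilinson \cite{Be} derived it from the existence of a motivic
$t$--structure. We are not aware of a derivation from either of the two
conjectures above. We prove the following three statements.

\smallskip

\emph{In characteristic zero, the Lefschetz conjecture is equivalent to
the conjunction of the variational conjecture and the sign conjecture.}

\smallskip

\emph{In positive characteristic, the variational conjecture implies
the Lefschetz conjecture.}

\smallskip

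\emph{In every characteristic, the conjecture of Kimura and O'Sullivan
implies the Lefschetz conjecture.}

\smallskip

Each conjecture is understood here as an assertion about all varieties.
These are implications: we do not prove any of the conjectures
outright, and we are unable to remove the sign conjecture from the
first statement.

Let us describe the method. By the work of U.~Jannsen \cite{J}, the
sign conjecture provides a second cohomology theory $H'$, which factors
through numerical equivalence. Its groups have the same total dimension
as those of $H$, but a correspondence may have smaller rank in $H'$
than in $H$. The Lefschetz conjecture follows if this does not happen
for multiplication by the class of a fiber of a pencil. We therefore
have to recover a rank from dimensions. For the variational conjecture
we use a high exterior power, under convolution on an elliptic curve,
of the direct image of the constant sheaf. For finite-dimensional
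motives we use the limit of a double cover whose branch points collide.

\ssec{Contents}
In Sect.~1 we state the conjectures and our results.

\smallskip

In Sect.~2 we reduce the Lefschetz conjecture to a property of pencils.

\smallskip

In Sect.~3 we recall the construction of $H'$ and compare ranks in $H$
and in $H'$.

\smallskip

In Sect.~4 we prove a vanishing statement for convolution powers, and
in Sect.~5 we combine it with the variational conjecture.

\smallskip

Sect.~6 treats finite-dimensional motives. It is independent of
Sects.~4 and~5.

\ssec{Notation and conventions}
The ground field $k$ is algebraically closed and of infinite
transcendence degree over its prime field; for instance, $k=\mathbb C$.
We fix a prime $\ell$ invertible in $k$ and write
$H(X)=\bigoplus_i H^i(X,\Ql)$. Direct images are derived. Tate twists
are omitted, except in Sect.~6.

Cycles have rational coefficients. A linear map $H^i(X)\to H^j(X')$ is
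called \emph{algebraic} if it is induced by a cycle on $X\times X'$; no
condition is imposed on the action of this cycle in other degrees.
Composites and transposes of algebraic maps are algebraic.

We denote by $\Chow$ the category of Chow motives over $k$, by $\M$ the
category of motives modulo homological equivalence, and by $h(X)$ the
contravariant motive of $X$. Both categories carry the commutativity
constraint coming from the product of varieties, so that $H$ is a
tensor functor to super vector spaces. Tensor functors are always
symmetric. For a super vector space, $\dim$ is the total dimension.

\section{Statement of the results}

In this section we formulate the two main theorems and derive the
statements made in the Introduction.

\ssec{The conjectures}
Consider the following assertions, in which $X$ runs over all smooth
projective connected varieties over $k$.

\smallskip

\noindent (B) For $i\le r=\dim X$ and every ample class $\eta$, the
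inverse $\theta_i$ of $\eta^{r-i}:H^i(X)\to H^{2r-i}(X)$ is algebraic.

\smallskip

\noindent (S) The projector of $H(X)$ onto its even part is the class
of a cycle on $X\times X$.

\smallskip

\noindent (V) Let $p:\X\to S$ be a smooth projective morphism to a
smooth connected variety, and $\alpha$ a global section of
$R^{2j}p_*\Ql$. If $\alpha_s$ is the class of a cycle for one
$s\in S(k)$, then it is so for every $s\in S(k)$.

\smallskip

\noindent (K) The Chow motive $h(X)$ is \emph{finite-dimensional}: it
is of the form $M^+\oplus M^-$ with $\Lambda^nM^+=0$ and
$\on{Sym}^nM^-=0$ for large $n$.

\smallskip

For the other forms of (B), and for the fact that it implies the
algebraicity of the K\"unneth projectors and hence (S), see \cite{Kl}.
Assertion (K) also implies (S), since $H(M^+)$ is even and $H(M^-)$ is
odd.

\begin{thm}\label{main V}
Assertions \emph{(S)} and \emph{(V)} together imply \emph{(B)}.
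\end{thm}

\begin{thm}\label{main K}
Assertion \emph{(K)} implies \emph{(B)}.
\end{thm}

\begin{cor}
If $\on{char}k=0$, then \emph{(B)} is equivalent to the conjunction of
\emph{(S)} and \emph{(V)}. If $\on{char}k=p>0$, then \emph{(V)} implies
\emph{(B)}.
\end{cor}

\begin{proof}
In characteristic zero (B) implies (V) by \cite{A1}, which gives the
first claim. In characteristic $p$, any $X$ is a fiber of a smooth
projective family whose base is smooth and connected, both being
defined over $\overline{\mathbb F}_p$. The K\"unneth projectors of the
fibers are global sections over the base. They are algebraic at the
$\overline{\mathbb F}_p$--points, by the theorem of Katz and Messing
\cite{KM}. Thus (V) implies (S), and Theorem~\ref{main V} applies.
\end{proof}

\begin{cor}
Suppose that all complex Chow motives are finite-dimensional. Then,
over $\mathbb C$, homological and numerical equivalence coincide, the
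variational Hodge conjecture holds, and the Hodge conjecture holds for
abelian varieties.
\end{cor}

Indeed, these are consequences of (B): see \cite{Kl} for the first and
\cite{A1} for the other two.

\section{Reduction to pencils}

In this section we isolate the statement that will be proved in
Sects.~5 and~6.

\ssec{Generic fibers}
Let $k_0\subset k$ be an algebraically closed subfield of finite
transcendence degree. Let $\X\to S$ be a projective, generically smooth
morphism of smooth connected varieties over $k_0$. A point $s\in S(k)$
is \emph{generic} if it lies over the generic point of $S$. Such points
exist by our assumption on $k$. The absolute Galois group of $k_0(S)$
then acts on $H(\X_s)$, and we call this action the monodromy.

\begin{lem}\label{mean}
Let $s$ be generic, and let $\alpha\in H(\X_s)$ be the class of a cycle.
Then the monodromy orbit of $\alpha$ is finite, and the mean of this
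orbit is the restriction of the class of a cycle on $\X$.
\end{lem}

\begin{proof}
By specialization, $\alpha$ is the class of a cycle defined over the
algebraic closure of $k_0(S)$, hence over a finite normal extension of
$k_0(S)$. The mean of its conjugates descends to $k_0(S)$, because the
coefficients are rational. We take its closure in $\X$.
\end{proof}

\ssec{Pencils}\label{pencils}
Let $X$ have dimension $r\ge2$. After replacing $\eta$ by a multiple,
we may choose a Lefschetz pencil of hyperplane sections
(\cite{SGA7}, Exp.~XVII). Let $\kappa:Z\to X$ be its base locus,
$\beta:Y\to X$ the blow-up of $Z$, and $f:Y\to\PP^1$ the resulting
morphism. The varieties $Z$ and $Y$ are smooth, and $f$ has finitely
many critical points.

Let $W$ be a smooth fiber of $f$. We write
$$\rho:H(Y)\to H(W),\qquad \gamma:H(W)\to H(Y),\qquad \varphi=\gamma\rho$$
for the restriction, the Gysin map, and the multiplication by $[W]$.
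Neither $\varphi$ nor the kernel of $\rho$ depends on the choice of $W$.

We say that the pencil has \emph{property} (L) if there is an algebraic
correspondence $\Theta$ on $Y$, lowering degrees by $2$, such that
\begin{equation}\label{L}
\rho\,\Theta\,\varphi=\rho .
\end{equation}

\begin{prop}\label{reduction}
If all Lefschetz pencils have property \emph{(L)}, then \emph{(B)}
holds.
\end{prop}

\begin{proof}
We use induction on $r$, the case $r\le1$ being clear. For given $X$ we
construct $\theta_i$ by induction on $i$. As $\theta_r$ is the identity,
we may suppose that $i\le r-1$. We use the weak Lefschetz theorem for
$\kappa$ and for the inclusion $\iota:W\to X$.

For $m\le r-3$ the map $\kappa^*:H^m(X)\to H^m(Z)$ is bijective. Since
$\kappa_*\kappa^*=\eta^2$, its inverse is
$$\mu_m=\theta_m\,\eta^{r-m-2}\,\kappa_* .$$
In particular $\mu_{i-2}$ is algebraic, by induction. (We set $\mu_m=0$
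for $m<0$.)

Let $e:H^{i-2}(Z)\to H^i(Y)$ be the pull-back to the exceptional divisor
followed by the Gysin map. Every $y\in H^i(Y)$ is uniquely of the form
$\beta^*x'+e(z)$, and $x'$ and $z$ are obtained from $y$ by algebraic
maps. Define an algebraic map $\nu:H^i(Y)\to H^i(X)$ by
$$\nu(y)=x'+\eta\,\mu_{i-2}(z).$$
The exceptional divisor meets $W$ transversally along $Z$. Hence
$\rho e(z)=\iota^*(\eta\,\mu_{i-2}(z))$, and so $\iota^*\nu=\rho$. As
$\iota^*$ is injective on $H^i(X)$, formula \eqref{L} gives
\begin{equation}\label{left inverse}
\nu\,\Theta\,\varphi\,\beta^*=\on{id}\quad\text{on }H^i(X).
\end{equation}

Suppose first that $i\le r-2$. Then $\iota^*:H^i(X)\to H^i(W)$ is
bijective. Since $\varphi\beta^*=\gamma\iota^*$, its inverse is the
algebraic map $\lambda=\nu\Theta\gamma$. We have
$\eta^{r-i}=\iota_*\eta^{r-1-i}\iota^*$, and $\iota_*$ is the transpose
of $\iota^*$. Therefore $\theta_i=\lambda\,\theta_i^W\,{}^t\lambda$,
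where $\theta^W_i$ is the corresponding map for $W$. It is algebraic by
induction on $r$.

Now let $i=r-1$ and $x\in H^{r-1}(X)$. The map
$\kappa_*:H^{r-1}(Z)\to H^{r+3}(X)$ is the transpose of $\kappa^*$ in
degree $r-3$, so its inverse is ${}^t\mu_{r-3}$. The class $[W]$ is the
difference of $\beta^*\eta$ and the exceptional divisor. Hence
$$\varphi\beta^*x=\beta^*(\eta x)-e(\kappa^*x)
=\bigl(\beta^*-e\circ{}^t\mu_{r-3}\circ\eta\bigr)(\eta x).$$
Substituting in \eqref{left inverse}, we obtain an algebraic map which
sends $\eta x$ to $x$.
\end{proof}

\section{The numerical realization}

Throughout this section we assume (S). The construction below is due to
Jannsen \cite{J}; see also \cite{AK}.

\ssec{The functor $H'$}
Every object of $\M$ is canonically the sum of an object with even
cohomology and an object with odd cohomology. If an endomorphism is
numerically trivial, then all its powers have trace zero on both parts,
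so it is nilpotent.

The category $\overline\M$ of motives modulo numerical equivalence is
abelian and semisimple \cite{J}. Change its commutativity constraint by
the sign rule attached to the above decomposition. Then all objects
have non-negative integral dimension, and by \cite{De1},
Th\'eor\`eme~7.1, there is a fiber functor over some field of
characteristic zero. Restoring the signs, we obtain a tensor functor
$H'$ from $\M$ to super vector spaces, which factors through an exact
faithful functor on $\overline\M$.

For every motive $M$ the even parts of $H(M)$ and $H'(M)$ have the same
dimension, and so do the odd parts. We write $H'(X)$ for $H'(h(X))$.
This is a supercommutative algebra satisfying Poincar\'e duality.

\ssec{Split morphisms}
A morphism $u:M\to N$ of $\M$ will be called \emph{split} if $uvu=u$
for some $v:N\to M$. Equivalently, $u$ is the direct sum of an
isomorphism and a zero morphism.

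\begin{lem}\label{rank}
For every morphism $u$ of $\M$ we have $\rk H'(u)\le\rk H(u)$. Equality
holds if and only if $u$ is split.
\end{lem}

\begin{proof}
In $\overline\M$ there are decompositions $M=M_1\oplus M_2$ and
$N=N_1\oplus N_2$ for which $u$ is the sum of an isomorphism
$M_1\to N_1$ and zero. Numerically trivial endomorphisms being
nilpotent, these decompositions lift to $\M$, and the component
$M_1\to N_1$ of $u$ is invertible in $\M$. By row and column operations
we may arrange that $u=u_1\oplus u_2$, with $u_1$ invertible and $u_2$
numerically trivial. Then
$$\rk H'(u)=\dim H(M_1),\qquad \rk H(u)=\dim H(M_1)+\rk H(u_2).$$
If the ranks agree, then $u_2=0$ and $u$ is split. The converse is
clear.
\end{proof}

\section{Convolution powers}

The results of this section are unconditional. We keep the notation of
Sect.~\ref{pencils}.

\ssec{The direct image of the constant sheaf}
By the decomposition theorem \cite{BBD}, $f_*\Ql[r]$ is a sum of shifted
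simple perverse sheaves. The critical points of $f$ are isolated, so
only the summands of perverse degree $0$ have vanishing cycles. The
others are lisse on $\PP^1$, hence constant. Thus
\begin{equation}\label{decomposition}
f_*\Ql\simeq C_{\PP^1}\oplus P[-r],
\end{equation}
where $C$ is a graded vector space and $P$ is a semisimple perverse
sheaf without lisse summands.

On a complete curve, the cohomology of such a perverse sheaf is
concentrated in degree $0$. At a point where it is lisse, its stalk is
in degree $-1$. Hence
$$H(Y)=\bigl(C\otimes H(\PP^1)\bigr)\oplus H^0(\PP^1,P),$$
and
\begin{equation}\label{kernels}
\ker\rho=\ker\varphi=\bigl(C\otimes H^2(\PP^1)\bigr)\oplus H^0(\PP^1,P).
\end{equation}

\ssec{Passage to an elliptic curve}\label{elliptic}
Let $E$ be an elliptic curve, and let $\pi:E\to\PP^1$ be a quotient map
for the involution $-1$. Suppose that $f$ is smooth over the branch
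points of $\pi$. Then $Y'=Y\times_{\PP^1}E$ is smooth and projective,
and the projection $f':Y'\to E$ has finitely many critical points. We
have $f'_*\Ql\simeq C_E\oplus P'[-r]$, where $P'=\pi^*P$ is perverse and
semisimple.

The sheaf $P'$ has no lisse summands. Indeed, let $Q$ be a simple
summand of $P$. The involution permutes the isomorphism classes of
simple summands of $\pi^*Q$ transitively. If one of them were lisse,
then $\pi^*Q$ would be lisse. This is impossible, because $\pi$ is
\'etale over the singular points of $Q$.

Fix an integer $d>\chi(E,P')$ and put $T=(Y')^d$. Consider the morphism
$$\Sigma:T\to E,\qquad (y_1,\dots,y_d)\mapsto f'(y_1)+\dots+f'(y_d).$$
It has finitely many critical points, and it is invariant under the
symmetric group $S_d$. Let $\eps$ be the character $\on{sgn}^{r+1}$ of
$S_d$. A superscript $\eps$ will denote the isotypic component.

The next proposition is a variant of Deligne's vanishing theorem for
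symmetric powers along the Abel--Jacobi map (\cite{Dr}, Appendix). Our
proof uses twists by characters, in the manner of \cite{KW}.

\begin{prop}\label{constant}
The complex $(\Sigma_*\Ql)^\eps$ is a sum of shifted constant sheaves.
\end{prop}

\begin{proof}
The complex $\Sigma_*\Ql$ is the $d$--th convolution power of
$C_E\oplus P'[-r]$. The convolution of a constant complex with any
complex is constant. So it suffices to show that
$K=\bigl((P'[-r])^{*d}\bigr)^\eps$ vanishes.

Let $L$ be a local system of rank one on $E$. Its pull-back under the
addition map $E^d\to E$ is $L^{\boxtimes d}$. The cohomology of
$P'[-r]\otimes L$ is concentrated in degree $r$, and has dimension
$\chi(E,P')$. By the K\"unneth formula and the choice of $\eps$,
$$H(E,K\otimes L)\simeq\Lambda^dH^0(E,P'\otimes L)=0 .$$

By the decomposition theorem, $K$ is a sum of shifted simple perverse
sheaves. Let $Q$ be one of them. Then $H(E,Q\otimes L)=0$ for all $L$.
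In particular $\chi(E,Q)=0$, so $Q$ is lisse by the
Grothendieck--Ogg--Shafarevich formula. It has rank one, as $\pi_1(E)$
is abelian. Taking for $L$ its inverse, we reach a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main V}}

In this section we assume (S) and (V), and prove that every Lefschetz
pencil has property (L).

\ssec{Choice of the elliptic curve}\label{choice}
Choose the coordinate on $\PP^1$ so that $f$ is smooth over $\infty$.
Let $k_0$ be an algebraically closed field of definition of $f$, of
finite transcendence degree. We take for $E$ a generic fiber of a
non-isotrivial family of elliptic curves over $k_0$. The monodromy of
this family is Zariski dense in $SL(H^1(E))$ (\cite{De2}, Sect.~3.5).

Let $x:E\to\PP^1$ be a Weierstrass coordinate, and let $k_1\supset k_0$
be a field of the same kind over which $E$ and $x$ are defined. We put
$\pi=x+g$, where $g\in\Aff^1(k)$ is generic over $k_1$. The hypothesis of
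Sect.~\ref{elliptic} is then satisfied.

Let $\Phi$ be the multiplication by the class of a fiber of $\Sigma$,
acting on $h(T)^\eps$. The following lemma is the only place where (V)
is used.

\begin{lem}\label{Phi}
The morphism $\Phi$ is split.
\end{lem}

\begin{proof}
Let $U\subset E$ be the open set over which $\Sigma$ is smooth, and fix
$t\in U(k)$. The projector $e_\eps$ onto $H(T_t)^\eps$ is the class of a
cycle on $T_t\times T_t$, and this class lies in
$H(T_t)^\eps\otimes H(T_t)^\eps$. By Proposition~\ref{constant} it
extends to a global section $\alpha$ over $U\times U$, for the family
$T\times T\to E\times E$.

By (V), $\alpha$ is algebraic at a generic point of $U\times U$. By
Lemma~\ref{mean}, its value there is the restriction of the class of a
cycle $\Xi$ on $T\times T$. The section defined by $\Xi$ then coincides
with $\alpha$ on all of $U\times U$. At the point $(t,t)$ this says that
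$\rho_t\,\Xi\,\gamma_t=e_\eps$, where $\rho_t$ and $\gamma_t$ are the
restriction and Gysin maps of $T_t\subset T$. Composing with $\gamma_t$
on the left and $\rho_t$ on the right, we get $\Phi\,\Xi'\,\Phi=\Phi$,
where $\Xi'$ is the component of $\Xi$ on $h(T)^\eps$.
\end{proof}

\ssec{Multiplication by classes of degree one}
The involution of $Y'$ gives a decomposition
$h(Y')=h(Y)\oplus h(Y')^-$. It acts by $-1$ on $h^1(E)$. Hence the cup
product defines a morphism
$$m:h(Y)\otimes h^1(E)\to h(Y')^- .$$
We will show that $m$ is split. The first step concerns the analogue for
$H'$ of the derivative complex of Green and Lazarsfeld \cite{GL}.

\begin{lem}\label{rank a}
Let $G$ be either $H$ or $H'$, and let $a$ be a non-zero element of
$G(h^1(E))$. Then multiplication by $a$, as a map $G(Y)\to G(Y')^-$, has
rank
$$\tfrac14\bigl(\dim H(Y')-|\chi(Y')|\bigr).$$
\end{lem}

\begin{proof}
Complete $a$ to a basis $a,b$ of $G(h^1(E))$. The algebra $G(E)$ is the
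exterior algebra on $a$ and $b$. It acts on $G(T)^\eps$ through
$\Sigma^*$, and $ab$ acts as a non-zero multiple of $G(\Phi)$.

By Proposition~\ref{constant}, $H(T)^\eps$ is a free $H(E)$--module, so
$\rk H(\Phi)=\frac14\dim H(T)^\eps$. By Lemmas~\ref{Phi} and~\ref{rank},
the same relation holds for $H'$. A module over the exterior algebra on
$a,b$, whose dimension is four times the rank of $ab$, is free. Hence
$G(T)^\eps$ is acyclic for the differential given by multiplication by
$\Sigma^*a$.

Let $V$ be the cohomology of $G(Y')$ for multiplication by $a$. The
class $\Sigma^*a$ is the sum of the pull-backs of $a$ from the $d$
factors. Therefore $(V^{\otimes d})^\eps=0$. If $v\in V$ has the parity
of $r+1$, then $v^{\otimes d}$ lies in $(V^{\otimes d})^\eps$, and so
$v=0$. Thus $V$ has a single parity, and $\dim V=|\chi(Y')|$.

It follows that multiplication by $a$ on $G(Y')$ has rank
$\frac12(\dim H(Y')-|\chi(Y')|)$. It is the sum of two maps,
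$G(Y)\to G(Y')^-$ and $G(Y')^-\to G(Y)$. Up to signs, they are
transposes of each other, so they have the same rank.
\end{proof}

\begin{lem}\label{m}
The morphism $m$ is split.
\end{lem}

\begin{proof}
In the theory $H$, multiplication by $a$ kills $C\otimes H^2(\PP^1)$. It
also kills $H^0(\PP^1,P)$, because $H^1(E,P')=0$. Its image on $H(Y)$ is
therefore $C\otimes a$, and the image of $H(m)$ is $C\otimes H^1(E)$. So
$\rk H(m)$ is twice the number in Lemma~\ref{rank a}.

By Lemma~\ref{mean} and the choice of $E$, every endomorphism of
$h(Y)\otimes h^1(E)$ commutes with $SL(H^1(E))$. It is therefore of the
form $u\otimes\on{id}$, and $u$ is algebraic, being a rational multiple
of its partial trace. The kernel of $m$ in the semisimple category
$\overline\M$ is the image of an endomorphism. Hence it is of the form
$N\otimes h^1(E)$, for a numerical submotive $N$ of $h(Y)$.

Consequently, the kernel of multiplication by $a\ne0$ on $H'(Y)$ is
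$H'(N)$, and $\rk H'(m)$ is also twice the number in
Lemma~\ref{rank a}. We conclude by Lemma~\ref{rank}.
\end{proof}

\ssec{Monodromy in the parameter $g$}
Let $L$ be the anti-invariant part of $x_*\Ql$. Its stalk at $\infty$
is zero. Let $L_g$ be its translate by $g$. By \eqref{decomposition},
$$H(Y')^-=I\oplus I',\qquad I=C\otimes H^1(E),\qquad
I'=H^0(\PP^1,P\otimes L_g).$$
The variety $Y'$ is a generic fiber of the family
$$\Y'=\{(y,e,g)\in Y\times E\times\Aff^1\mid f(y)=x(e)+g\}\to\Aff^1,$$
which is defined over $k_1$. The monodromy preserves $I$ and $I'$, and
acts trivially on $I$.

\begin{lem}\label{coinvariants}
The space $I'$ has no non-zero monodromy coinvariants.
\end{lem}

\begin{proof}
The variety $\Y'$ is smooth: where $f(y)\ne\infty$ it is open in
$Y\times E$, and near the remaining points it is smooth over
$E\times\Aff^1$. Let $K$ be the direct image with compact supports of
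$P(u)\otimes L(u-g)$ under the projection of the $(u,g)$--plane to the
$g$--line. Since $L_\infty=0$, it is, up to a shift, a summand of the
direct image of the constant sheaf on $\Y'$. So $K$ is semisimple. Its
generic stalk is $I'$, placed in degree $0$.

If $I'$ had a trivial quotient, then $K$ would have the constant sheaf
as a summand, and $H^2_c(\Aff^1,K)$ would be non-zero. But the change of
variables $(u,g)\mapsto(u,u-g)$ gives
$$H_c(\Aff^1,K)\simeq H_c(\Aff^1,P)\otimes H_c(\Aff^1,L).$$
The second factor is $H^1(E)$, in degree $1$. The first is concentrated
in degree $0$, because $P$ is lisse at $\infty$ and so has no constant
summand on $\Aff^1$. Hence $H^2_c(\Aff^1,K)=0$.
\end{proof}

\ssec{Conclusion of the proof}
By Lemma~\ref{m} there is a morphism $s$ with $msm=m$. The monodromy
commutes with $H(m)$ and acts trivially on its source. By
Lemma~\ref{mean} we may replace $s$ by its mean, and thus assume that it
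is monodromy invariant. Then $s$ kills $I'$, by
Lemma~\ref{coinvariants}. So $p=ms$ is the projector onto $I$ along
$I'$.

Denote by $\dagger$ the adjoint for Poincar\'e duality. By
Lemma~\ref{coinvariants} the spaces $I$ and $I'$ are orthogonal, so
$p^\dagger=p$. Therefore
$$(m^\dagger m)(ss^\dagger)(m^\dagger m)=m^\dagger p\,p^\dagger m
=m^\dagger m,$$
and $m^\dagger m$ is split.

For $y,y'\in H(Y)$ and $a,b\in H^1(E)$, the integral of $yy'ab$ over
$Y'$ is the product of $\int_E ab$ and $\int_Y yy'[W]$. This means that
$m^\dagger m$ is, up to signs, the morphism
$\varphi\otimes\on{id}_{h^1(E)}$. By Lemma~\ref{rank}, $\varphi$ has the
same rank in $H$ and in $H'$, and is split. Thus
$\varphi\Theta\varphi=\varphi$ for some algebraic $\Theta$. In view of
\eqref{kernels}, this is the relation \eqref{L}. Theorem~\ref{main V}
now follows from Proposition~\ref{reduction}.\qed

\section{Proof of Theorem~\ref{main K}}

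In this section we assume (K). Then (S) holds and Sect.~3 applies. The
idea of transporting finiteness properties of motives by nearby cycles
comes from J.~Ayoub \cite{Ay3}.

\ssec{Finite-dimensional complexes}
Let $K^b(\Chow)$ be the homotopy category of bounded complexes of Chow
motives. It is a rigid tensor category, and the definition of a
finite-dimensional object makes sense in it.

\begin{prop}\label{complexes}
Let $M^\bullet$ be a finite-dimensional object of $K^b(\Chow)$. Then all
its differentials $\partial^i$ are split in $\M$.
\end{prop}

\begin{proof}
Write $M^\bullet\simeq M^+\oplus M^-$ as in the definition. Let
$n^+$ and $n^-$ be the categorical traces of the identities of $M^+$ and
$M^-$. Let $G$ be either $H$ or $H'$. Applying $G$ termwise, and then
taking cohomology with its total parity, we obtain a tensor functor from
$K^b(\Chow)$ to super vector spaces. It sends $M^+$ to an even space of
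dimension $n^+$, and $M^-$ to an odd space of dimension $-n^-$. Hence
$$\sum_i\dim G(M^i)-2\sum_i\rk G(\partial^i)=n^+-n^- .$$
So the sum of the ranks of the $\partial^i$ is the same for $H$ and for
$H'$. The assertion follows from Lemma~\ref{rank}.
\end{proof}

\ssec{Nearby cycles and weight complexes}\label{inputs}
For a scheme $S$, let $\DM(S)$ be the triangulated category of \'etale
motives over $S$ with rational coefficients. For $p:X\to\on{Spec}F$
proper, with $F$ a field, we put $h(X)=p_*\one$. This agrees with the
embedding of Chow motives in $\DM(F)$. Let $\LL=\one(-1)[-2]$ be the
Lefschetz motive.

Let $R$ be the henselization of $k[t]$ at $t=0$, and $F$ its field of
fractions. We use three known results.

\smallskip

(i) For $\X$ quasi-projective over $R$, with special fiber $\X_0$,
there is a nearby cycles functor $\Psi_\X:\DM(\X_F)\to\DM(\X_0)$, together
with a natural morphism $M|_{\X_0}\to\Psi_\X(M|_{\X_F})$ for
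$M\in\DM(\X)$. These are compatible with smooth pull-back and projective
direct image. For $\X=\on{Spec}R$ the functor $\Psi:\DM(F)\to\DM(k)$ is
a tensor functor. See \cite{Ay2}, Sect.~10, and \cite{Ay1}, Sect.~3.5,
for characteristic zero.

\smallskip

(ii) There is a triangulated tensor functor, the weight complex, from
the category of geometric motives in $\DM(k)$ to $K^b(\Chow)$, which is
the identity on $\Chow$. It is constructed in \cite{Bo1,Bo2}, and its
tensor structure in \cite{Ao}.

\smallskip

(iii) A Chow motive over a field is finite-dimensional if and only if
it becomes so after an extension of that field \cite{Vi}. In particular
(K) implies that all Chow motives over $F$ are finite-dimensional: such
a motive comes from a finitely generated field, which embeds in $k$.

\ssec{A degenerating double cover}
Let $f:Y\to\PP^1$ and $W$ be as in Sect.~\ref{pencils}. Choose the
coordinate so that $W=f^{-1}(0)$. Consider the family of conics
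$$\C=\{uv=tw^2\}\subset\PP^2_R,$$
and the morphism $q=(u+v:w):\C\to\PP^1$. The special fiber $\C_0$
consists of two lines meeting at a point $o$. The morphism $q$ maps each
of them isomorphically onto $\PP^1$, and $q(o)=0$.

Put $\Y=Y\times_{\PP^1}\C$. Its special fiber $\Y_0$ is the union of two
copies of $Y$, glued along $W$. At the points of $\C_0-o$ the morphism
$\C\to\PP^1_R$ is \'etale, so $\Y$ is smooth over $R$ at the points of
$\Y_0-W$. At the points of $W$ the morphism $\Y\to\C$ is smooth. As $\Y$
is projective over $R$ and $\C_F$ is smooth, it follows that $\Y_F$ is
smooth.

\begin{lem}\label{limit}
The motive $\Psi h(\Y_F)$ is geometric, and its weight complex is
isomorphic to a complex of the form
$$h(W)\otimes\LL\longrightarrow h(Y)\oplus h(Y)
\xrightarrow{(\rho,-\rho)}h(W),$$
placed in degrees $-1,0,1$.
\end{lem}

\begin{proof}
By (i), the cone of $\one\to\Psi_\C\one$ is supported at $o$. Call it
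$N$. Taking direct images, we obtain a distinguished triangle
$$h(\C_0)\to\Psi h(\C_F)\to N .$$
The morphism $(u:w)=(tw:v):\C\to\PP^1_R$ is an isomorphism on the
generic fiber. So the composite $h(\PP^1)\to h(\C_0)\to\Psi h(\C_F)$ is
invertible. On the special fiber this morphism contracts one line and
is an isomorphism on the other, whence $h(\C_0)\simeq h(\PP^1)\oplus\LL$.
It follows that $N\simeq\LL[1]$.

By the compatibility with smooth pull-back, the cone of
$\one\to\Psi_\Y\one$ is supported on $W$, where it is the pull-back of
$N$. Hence there is a distinguished triangle
$$h(W)\otimes\LL\to h(\Y_0)\to\Psi h(\Y_F).$$
By the Mayer--Vietoris triangle, the weight complex of $h(\Y_0)$ is
$(\rho,-\rho):h(Y)\oplus h(Y)\to h(W)$, in degrees $0$ and $1$. The
lemma follows by taking the cone.
\end{proof}

\ssec{Conclusion of the proof}
By Sect.~\ref{inputs}, the complex of Lemma~\ref{limit} is the image of
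a finite-dimensional motive under a tensor functor. So it is
finite-dimensional, and $(\rho,-\rho)$ is split by
Proposition~\ref{complexes}. Then $\rho$ is split as well: there is a
cycle $\sigma$ on $W\times Y$ with $\rho\sigma\rho=\rho$.

This holds for every smooth fiber $W$. Take $W$ generic over a field of
definition of $f$, and regard $W\times Y$ as a generic fiber of the
morphism $Y\times Y\to\PP^1$ given by $f$ on the first factor. The map
$\rho$ is monodromy invariant, so the mean of the orbit of $\sigma$
satisfies the same equation as $\sigma$. By Lemma~\ref{mean}, this mean
is the restriction of a cycle $\Theta$ on $Y\times Y$. As a map from
$H(W)$ to $H(Y)$ it is therefore equal to $\Theta\gamma$. We obtain
$$\rho\,\Theta\,\varphi=\rho\,\Theta\,\gamma\,\rho=\rho,$$
which is property (L). Theorem~\ref{main K} follows from
Proposition~\ref{reduction}.\qed

\end{document}
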